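# Beyond Behrend in the (7,4)-problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct linear triple systems on $n$ vertices with $n^2/(\log n)^{O(\log\log n)}$ edges in which no seven vertices span four edges. The best previous lower bound, $n^2e^{-O(\sqrt{\log n})}$, goes back to Ruzsa and Szemerédi. The same construction gives an improvement of the same size for the star chromatic index and for the Erdős–Gyárfás $(5,9)$-problem. We also show that the supersaturation form of the $(7,4)$-conjecture is false, and that the related rainbow four-cycle problem has a construction with only a polylogarithmic loss.

## 1. Introduction

Let $f_3(n,v,e)$ be the largest number of edges in an $n$-vertex triple system in which no $v$ vertices span $e$ edges. The Brown–Erdős–Sós conjecture [3] says that $f_3(n,e+3,e)=o(n^2)$ for each fixed $e\ge3$. Ruzsa and Szemerédi [14] proved the case $e=3$. The first open case is the $(7,4)$-problem.

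Füredi and Gyárfás [8] expressed this case through linear Turán numbers. Up to constant factors, it asks for $\mathrm{ex}_{\rm lin}(n,\{P,C_{14}\})$, where the Pasch configuration $P$ and the configuration $C_{14}$ are the two tripartite linear systems with four triples on at most seven points.

### Previous bounds

The best known lower bound is the one inherited from the $(6,3)$-problem [14] (see [13] for a recent account):
$$f_3(n,7,4)\ge n^2e^{-O(\sqrt{\log n})}.$$
It uses Behrend's progression-free sets [2]. Refinements of Behrend's construction, such as [6, 9], improve the constant in the exponent but not the shape of the bound. By the theorems of Kelley and Meka [12] and of Jaber, Liu, Lovett, Ostuni and Sawhney [11], progression-free sets and corner-free sets have density at most $\exp(-(\log n)^{\Omega(1)})$. The standard constructions from such sets must therefore lose a factor of this form.

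Two colouring problems have been at the same barrier.

* A *star edge-colouring* is a proper edge-colouring with no two-coloured path or cycle of four edges. The least number of colours is the star chromatic index $\chi'_s(G)$. Dvořák, Mohar and Šámal [5] proved $\chi'_s(G)\le\Delta e^{O(\sqrt{\log\Delta})}$ for graphs of maximum degree $\Delta$.
* The Erdős–Gyárfás number $f(n,5,9)$ [7] is the least number of colours in an edge-colouring of $K_n$ in which every $K_5$ receives at least nine colours. Axenovich [1] proved $f(n,5,9)\le ne^{O(\sqrt{\log n})}$.

### New results

In all three problems we replace $\sqrt{\log n}$ in the exponent by $(\log\log n)^2$.

**Theorem 1.** For every sufficiently large $n$, there is a linear tripartite triple system on $n$ vertices with at least
$$n^2e^{-O((\log\log n)^2)}$$
edges in which no seven vertices span four edges.

This is a lower bound for both $f_3(n,7,4)$ and $\mathrm{ex}_{\rm lin}(n,\{P,C_{14}\})$. It also bounds $f_3(n,8,5)$, since five triples on eight vertices leave a vertex of degree at most one.

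**Theorem 2.** We have
$$f(n,5,9)\le\chi'_s(K_n)\le ne^{O((\log\log n)^2)}.$$
Every graph of maximum degree $\Delta\ge3$ has star chromatic index at most $\Delta e^{O((\log\log\Delta)^2)}$.

By the triangle removal lemma, a linear triple system with $\Omega(n^2)$ edges contains $\Omega(n^3)$ copies of the $(6,3)$-configuration. The analogous statement for $(7,4)$ is false.

**Theorem 3.** There is $c>0$ such that, for infinitely many $n$, some linear tripartite triple system with parts of size $n$ has at least $n^2/1000$ edges and at most $n^{3-c/\log\log n}$ sets of four edges spanning at most seven vertices.

Finally, Burr, Erdős, Graham and Sós [4] asked whether a graph with $n$ vertices and $\Omega(n^2)$ edges can be edge-coloured with $n$ colours so that every four-cycle is rainbow. Gyárfás and Sárközy [10] studied this question as a strengthening of the $(7,4)$-conjecture. The Ruzsa–Szemerédi construction gives $n^2e^{-O(\sqrt{\log n})}$ edges.

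**Theorem 4.** For every sufficiently large $n$, some $n$-vertex graph with at least $n^2/(\log n)^{O(1)}$ edges has a proper edge-colouring with at most $n$ colours in which every four-cycle is rainbow.

We do not decide whether $f_3(n,7,4)=o(n^2)$. Theorems 1 and 3 show that a proof of this could give neither a Kelley–Meka type bound nor a cubic number of configurations.

### The idea

Suppose $x+y=x'+y'$ in $\mathbb Z^d$. Then
$$\langle x,y\rangle+\langle x',y'\rangle-\langle x,y'\rangle-\langle x',y\rangle=-\|x-x'\|^2.$$
Thus one integer label with a small range detects whether $x=x'$. This is Behrend's convexity argument. In $\mathbb Z_Q^d$ it fails because sums wrap around, and the usual restriction that prevents wrapping costs a factor exponential in $d$.

We instead detect wrapping. Once $m$ coordinates are known to be free of it, we twist their low digits by small plane rotations. A bounded number of further labels then certifies that $2m$ new coordinates are free of it as well. In total, $O(\log d)$ labels handle $d$ coordinates. The resulting Latin square is defined by a triangular system of equations. A different triangular system was used recently by Kong, Shangguan and Wang [13] for the $(9,6)$-problem.

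All implied constants are absolute. We identify $\mathbb R^2$ with $\mathbb C$, and $\langle\cdot,\cdot\rangle$ always denotes the real inner product.

## 2. Squares in Latin arrays

A *Latin array* is a map $z:X\times Y\to Z$ that is injective on every row and every column. Its values are called *symbols*. A cell $e=(x,y)$ has three *vertices*, $e_1=x$, $e_2=y$ and $e_3=z(x,y)$. Taking $X,Y,Z$ to be disjoint, any set of cells is a linear tripartite triple system.

Throughout Sections 2–6, when $k\in\{1,2,3\}$ is given, **$i<j$ denote the other two indices**. In particular, $i\in\{1,2\}$.

A *square of type $k$* is a quadruple of cells $(e,e',f,f')$ with
$$e_k=e'_k,\qquad (f_i,f_j)=(e_i,e'_j),\qquad (f'_i,f'_j)=(e'_i,e_j).$$
It is *trivial* if $e=e'$. For a function $F$ on cells, put
$$\Delta F=F(e)-F(e'),\qquad \partial F=F(e)+F(e')-F(f)-F(f').$$

Given a square, call $F$ *$m$-local* if its value on each of the four cells is determined by the $m$-th vertex of that cell. If $F$ is $k$-local, then $\Delta F=0$. If vector-valued functions $A$ and $B$ are $i$-local and $j$-local respectively, then
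$$\partial\langle A,B\rangle=\langle\Delta A,\Delta B\rangle. \tag{1}$$

**Lemma 5.** Four distinct cells spanning at most seven vertices form a nontrivial square.

*Proof.* By linearity, four cells through one vertex span nine vertices. If exactly three pass through some vertex, they span at least $2+3+3=8$. So every degree is at most two, and each part contains at least two of the spanned vertices.

Consequently two parts, say $i$ and $j$, contain exactly two, and the four cells use all four pairs between them. Part $k$ contains at most three spanned vertices, so two cells share their $k$-th vertex. By linearity these two cells differ in both other parts. Take them as $e,e'$. ∎

The main construction is the following.

**Theorem 6.** For every sufficiently large $n$, there are an integer $R\le e^{O((\log\log n)^2)}$, an $n\times n$ Latin array with at most $Rn$ symbols, and a weight function $w$ from its cells to $\{1,\dots,R\}$, such that $\partial w\ne0$ for every nontrivial square.

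*Proof of Theorem 1 from Theorem 6.* Keep the cells with the most frequent weight. Among these, keep the cells with the $n$ most frequent symbols. At least $n^2/R^2$ cells remain, on at most $3n$ vertices. Every remaining square has $\partial w=0$, so it is trivial. Now apply Lemma 5 and replace $n$ by $\lfloor n/3\rfloor$. ∎

*Proof of Theorem 2 from Theorem 6.* Colour the edge $xy$ of $K_{n,n}$ by $(z(x,y),w(x,y))$. This is a proper colouring with at most $R^2n$ colours.

Suppose $v_0v_1v_2v_3v_4$ is a two-coloured path or four-cycle. Then
$$e=v_1v_2,\quad e'=v_2v_3,\quad f=v_0v_1,\quad f'=v_3v_4$$
form a nontrivial square of type 1 or 2. It has $w(f)=w(e')$ and $w(f')=w(e)$, so $\partial w=0$, a contradiction. Hence $\chi'_s(K_{n,n})\le R^2n$.

As in [5], split $K_{2m}$ into two copies of $K_m$ and one $K_{m,m}$, and use three disjoint palettes. An edge between the halves cannot lie between two edges of the same half, so no two-coloured path or cycle of four edges uses two palettes. Thus
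$$\chi'_s(K_{2m})\le2\chi'_s(K_m)+\chi'_s(K_{m,m}).$$
Iterating costs a factor $O(\log n)$ and proves the bound for $K_n$. The bound for general graphs follows from [5, Theorem 3.1], which states that
$$\chi'_s(G)\le\chi'_s(K_{\Delta+1})\cdot O\big((\log\Delta/\log\log\Delta)^2\big).$$

Finally, a properly coloured $K_5$ with at most eight colours has two colours that each appear twice. Their four edges form a path or a four-cycle. So every star edge-colouring gives each $K_5$ at least nine colours. ∎

## 3. Failure of supersaturation

The following proof shows, in its simplest form, the cancellation used later.

*Proof of Theorem 3.* Let $d$ be a large multiple of $5$, and put $q=4d$. Take $X,Y,Z$ to be copies of $\{\pm1\}^d\times\mathbb Z_q^d$, a set of size $m=(8d)^d$. Define a Latin square by giving the cell $((a,u),(b,v))$ the symbol $(g,h)$ determined by
$$b=ga,\qquad v=-gu+a+h,$$
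where products are coordinatewise.

Put $F=\langle a,v\rangle+\langle u,b\rangle\in\mathbb Z_q$. For a square of type 3,
$$\partial F=\langle\Delta a,-g\Delta u+\Delta a\rangle+\langle\Delta u,g\Delta a\rangle=4H\pmod q,$$
where $H$ is the Hamming distance between $a$ and $a'$.

Split $\mathbb Z_q$ into ten equal intervals, and keep the cells for which $F$ lies in the most frequent interval. At least $m^2/10$ cells remain. In a remaining square of type 3, $\partial F$ is congruent to an integer of absolute value less than $q/5$. Hence $H<d/5$ or $H>4d/5$.

A square of type $k$ is determined by $(e_k,e_i,e'_i)$. So there are at most $m^3$ squares of each type. By the Chernoff bound, at most $e^{-\Omega(d)}m^3$ squares of type 3 remain, including the trivial ones.

Now take the direct product of the three copies of this system obtained by cyclically permuting its parts. It is linear, has parts of size $n=m^3$, and has at least $n^2/1000$ edges. A square projects to a square of the same type in each factor, so there are at most $3e^{-\Omega(d)}n^3$ squares. Since $d=\Theta(\log n/\log\log n)$, Lemma 5 finishes the proof. ∎

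## 4. Twisting a pair of digits

**Lemma 7.** Let $\phi$ be an isometry of $\mathbb R^d$ and let $A\subset\mathbb Z^d$ be finite. There is an injection $T:A\to\mathbb Z^d$ with $\|T(p)-\phi(p)\|\le\sqrt d$ for all $p\in A$.

*Proof.* Let $U_p$ be the unit cube centred at $p$. Join $p\in A$ to $q\in\mathbb Z^d$ if $\phi(U_p)$ meets $U_q$. In that case $\|\phi(p)-q\|\le\sqrt d$. Comparing volumes verifies Hall's condition. ∎

**Lemma 8.** There is an absolute positive integer $\kappa$ such that, for every $N\ge2$, the open unit square contains disjoint open discs of radius at least $N^{-\kappa}$ and total area at least $1-N^{-2}$.

*Proof.* At stage $t=0,1,2,\dots$, consider the open grid squares of side $3^{-t}$. In each one that is disjoint from all earlier discs, insert its inscribed disc.

Let $S$ be a grid square of side $\sigma=3^{-t}$. After stage $t+1$, its central subsquare of side $\sigma/3$ meets a disc of radius at least $\sigma/6$. It therefore meets an open subdisc $B$ of radius exactly $\sigma/6$, and $B\subset S$. Since $\sqrt2/9<1/6$, a closed grid square of side $\sigma/9$ containing the centre of $B$ lies in $B$.

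Thus one of the $81$ subsquares of $S$ is completely covered. By induction, the uncovered area after stage $2m$ is at most $(80/81)^m$. All radii are then at least $3^{-2m}/2$. Taking $m=O(\log N)$ proves the lemma. ∎

Let $N$ be a large integer, and put
$$\lambda=N^7,\qquad M=N^{\kappa+10},\qquad \Gamma=\{0,\dots,M-1\}^2\subset\mathbb C.$$

**Lemma 9.** There are a set $\Gamma_0\subset\Gamma$ of size $(1-O(N^{-2}))M^2$, a map $c:\Gamma_0\to[0,M]^2$, and permutations $T_{a,g}$ of $\Gamma$, indexed by unit complex numbers $a,g$, with the following properties.

(i) For $p\in\Gamma_0$,
$$T_{a,g}(p)=c(p)+\bar g\,(p-c(p))+\lambda a+O(1).$$

(ii) If $p,p'\in\Gamma_0$ and $c(p)\ne c(p')$, then for all $a,g,a',g'$ and all $\theta\in\mathbb C$ with $|\theta|\le\sqrt2$,
$$\big\langle c(p)-c(p'),\;T_{a,g}(p)-T_{a',g'}(p')+\theta\big\rangle\ge2.$$

*Proof.* Scale the packing of Lemma 8 by $M$. Every radius is now at least $N^3\lambda$.

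For a disc with centre $c$ and radius $r$, put into $\Gamma_0$ all lattice points $p$ with $|p-c|\le r-2\lambda$, and set $c(p)=c$. There are at least
$$\pi(r-2\lambda-1)^2=(1-O(N^{-3}))\pi r^2$$
such points. This gives the bound on $|\Gamma_0|$.

Apply Lemma 7 to these points and the isometry $p\mapsto c+\bar g(p-c)+\lambda a$. The images lie within distance $r-\lambda+\sqrt2\le r-2$ of $c$. The injections for different discs therefore combine to an injection $\Gamma_0\to\Gamma$. Extend it arbitrarily to a permutation $T_{a,g}$. This proves (i).

In (ii), let the two discs have radii $r,r'$. Their centres are at distance $\delta\ge r+r'$. The inner product is at least
$$\delta\big(\delta-(r-2)-(r'-2)-\sqrt2\big)\ge2\delta\ge2.\qquad∎$$

## 5. The construction

Let $n$ be large and put $N=\lceil\log n\rceil$. Take $\lambda$ and $M$ as above, and set
$$Q=M^{14},\qquad E(\xi)=\exp(2\pi\sqrt{-1}\,\xi).$$
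For $0\le\xi<Q$ an integer, let $\xi[0],\dots,\xi[13]$ be its base-$M$ digits, so that $\xi[13]$ is the *leading digit*. We use this notation coordinatewise for vectors.

### Coordinates

Let $D$ be the least integer with $Q^D\ge2M^6n$. Then $6<D=O(N/\log N)$.

Take disjoint sets of coordinates $C_0,\dots,C_L$, called *layers*, with $|C_r|=6\cdot2^r$. Choose $L$ minimal so that their union $C$ has at least $D$ elements. Then
$$|C|\le2D+6\le N,\qquad 1\le L=O(\log N).$$
Declare $|C|-D$ coordinates of $C_L$ to be *frozen*. This serves only to adjust the size of the array.

For each $r<L$, fix the following data.

* A partition of $C_r$ into three *blocks* $I_{r,1},I_{r,2},I_{r,3}$, each split into $2^r$ ordered pairs of coordinates.
* A partition of $C_{r+1}$ into twelve *groups* $S_{r,0},\dots,S_{r,11}$, each of size $2^r$.
* For each $k\in\{1,2,3\}$ and $0\le s\le11$, a matching between the pairs of $I_{r,k}$ and the elements of $S_{r,s}$.

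For squares of type $k$, digit $s$ of block $I_{r,k}$ will control group $S_{r,s}$.

### Rows and columns

Call $x\in\{0,\dots,Q-1\}^C$ *admissible* if it satisfies the following conditions.

* **(A1)** For every $t\in C$,
$$M/N^2\le x_t[13]\le M-1-M/N^2,\qquad N\le x_t[12]\le M-1-N.$$
* **(A2)** For every pair $P$ of every block and every $s\le11$, we have $x[s]|_P\in\Gamma_0$.
* **(A3)** For $t\in C_0$, we have $x_t[13]=\lfloor M/2\rfloor$. Every frozen coordinate equals one fixed number satisfying (A1).

There are $Q^D/M^6\ge2n$ vectors satisfying (A3). Conditions (A1) and (A2) impose $O(N)$ requirements, and each fails for a proportion $O(N^{-2})$ of these vectors. So at least $n$ vectors are admissible. Let $X$ and $Y$ be copies of a set of $n$ admissible vectors.

### Symbols

For a cell $(x,y)$, put $u^1=x$ and $u^2=y$, and define
$$\tau^1=x[13]/M,\qquad \tau^2=y[13]/M,\qquad \tau^3=-\tau^1-\tau^2.$$

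We obtain $\tilde u^1,\tilde u^2$ from $u^1,u^2$ by the following replacements. For every $r<L$, every $k$, every $s\le11$ and every pair $P$ of $I_{r,k}$, let $t\in S_{r,s}$ be the coordinate matched to $P$. Set
$$\tilde u^i[s]|_P=T_{E(\tau^i_t),\,E(\tau^k_t)}\big(u^i[s]|_P\big). \tag{2}$$
Here $i\in\{1,2\}$ is determined by $k$, as always. All other digits are unchanged.

Finally, put
$$u^3=\tilde u^3=-\tilde u^1-\tilde u^2\in\mathbb Z^C,\qquad z(x,y)=u^3\bmod Q.$$

This is a Latin array. Indeed, suppose $x$ and $z$ are known. No digit in $C_L$ is changed, so we recover $y$ on $C_L$. If $y$ is known on $C_{r+1}$, then all permutations used on $C_r$ are known. On $C_r$ we can then compute $\tilde u^1$, recover $\tilde u^2$ from $z$, and invert the permutations to find $y$. The same argument recovers $x$ from $y$ and $z$.

The frozen coordinates of $z$ are constant, so the number of symbols is at most
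$$Q^D\le2M^6Qn=N^{O(1)}n.$$

We regard $u^m$, $\tilde u^m$ and $\tau^m$ as functions on cells. The residue $u^m\bmod Q$ is the $m$-th vertex of the cell. In each coordinate at most one of $u^1,u^2$ is changed, and only in digits $0,\dots,11$. Therefore
$$\tilde u^1+\tilde u^2+\tilde u^3=0,\qquad |u^1_t+u^2_t+u^3_t|<M^{12}, \tag{3}$$
and
$$u^m_t/Q=\tau^m_t+O(1/M)\qquad(m=1,2,3). \tag{4}$$

### Weights

Fix $k$ and $r<L$, and write $I=I_{r,k}$. Define functions on cells by
$$p_s=u^i[s]|_I,\qquad q_s=\tilde u^i[s]|_I\qquad(0\le s\le11),$$
$$q_{12}=\big\lfloor u^i|_I/M^{12}\big\rfloor,\qquad v_s=-M^{-s}u^j|_I\qquad(0\le s\le12).$$
Thus $\tilde u^i|_I=\sum_{s=0}^{12}M^sq_s$.

For $s\le11$, write $S=S_{r,s}$ and put
$$\alpha_s=\big(E(u^i_t/Q)\big)_{t\in S},\qquad \beta_s=\big(E(-u^j_t/Q)\big)_{t\in S}.$$
The fixed matching identifies $\mathbb R^I$ with $\mathbb C^S$.

Our *tests* are the following real-valued functions on cells, where $c$ is applied to each pair:
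$$\begin{aligned}
F_1&=\langle c(p_s),v_s\rangle &&(s\le11),\\
F_2&=\langle\alpha_s,v_s\rangle-\langle p_s,\beta_s\rangle &&(s\le11),\\
F_3&=\langle u^i|_S,u^j|_S\rangle &&(s\le11),\\
F_4&=\langle q_s,u^j|_I\rangle &&(s\le12).
\end{aligned}$$
We take these for all $k,r,s$. For each $k$ we also take the test
$$F_5=\langle\tilde u^i,\tilde u^j\rangle,$$
which uses all coordinates.

There are $O(\log N)$ tests, each of absolute value $O(NQ^2)=N^{O(1)}$. Round each test down and add a constant. This gives integer functions $G_0,G_1,\dots$ with values in $[0,W)$, for some integer $W=N^{O(1)}$. Define
$$w=1+\sum_\ell(2W)^\ell G_\ell.$$
Then $w\le N^{O(\log N)}=e^{O((\log\log n)^2)}$.

A sum of two values of $G_\ell$ is less than $2W$. By uniqueness of base-$2W$ expansions, $\partial w=0$ implies $\partial G_\ell=0$ for all $\ell$. Hence $\partial w=0$ implies
$$|\partial F|<2\ \text{ for every test }F,\qquad \partial F=0\ \text{ for every integer-valued test }F. \tag{5}$$
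The tests $F_3,F_4,F_5$ are integer-valued.

## 6. Proof of Theorem 6

Fix a square $(e,e',f,f')$ of type $k$ with $\partial w=0$. We must show that $e=e'$.

The *variation* of a function is its maximum minus its minimum over the four cells. Call a coordinate $t$ *settled* if $\tau^1_t$ and $\tau^2_t$ have variation zero. By (A3), all coordinates of $C_0$ are settled.

### Two observations

The functions $u^1$ and $u^2$ are 1-local and 2-local respectively. The symbol determines $u^3$ only modulo $Q$, so $u^3$ needs more care.

**Observation A.** If $u^3_t$ has variation less than $Q$, then it is 3-local. This holds whenever $t$ is settled.

The first assertion holds because congruent integers at distance less than $Q$ are equal. If $t$ is settled, (4) bounds the variation by $O(Q/M)$.

**Observation B.** Let $M^{12}\le\Lambda\le Q/N^3$. If $\Delta u^i_t$ is within $O(\Lambda)$ of a multiple of $Q$, then $u^1_t,u^2_t,u^3_t$ all have variation $O(\Lambda)$.

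Indeed, $\Delta u^k_t\equiv0\pmod Q$, so (3) shows that $\Delta u^j_t$ is also within $O(\Lambda)$ of a multiple of $Q$. The four cells use only the $i$-th and $j$-th vertices of $e$ and $e'$. Hence the four residues of $u^i_t$ lie in an arc of length $O(\Lambda)$ in $\mathbb Z_Q$, and so do those of $u^j_t$. By (3), the same holds for $u^k_t$.

By (A1), the values of $u^1_t$ and $u^2_t$ lie in $[Q/N^2,\,Q-Q/N^2]$. Two such values at circular distance $O(\Lambda)$ are at ordinary distance $O(\Lambda)$. This proves the claim for $u^1_t$ and $u^2_t$, and (3) then gives it for $u^3_t$.

### Passing to the next layer

**Lemma 10.** If $r<L$ and all coordinates of $C_r$ are settled, then all coordinates of $C_{r+1}$ are settled.

*Proof.* Use the notation of Section 5 for this $k$ and $r$. We prove by downward induction on $s=12,11,\dots,0$ that $\Delta q_s=0$ and, when $s\le11$, that all coordinates of $S=S_{r,s}$ are settled.

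Assume this for all larger values of $s$. Since $I$ is settled, Observation A shows that $u^j|_I$ is $j$-local and $u^k|_I$ is $k$-local. On $I$ only $u^i$ is twisted, so (3) gives $\Delta u^j|_I=-\Delta\tilde u^i|_I$. The digits above position $s$ cancel by the induction hypothesis. Therefore
$$\Delta v_s=\Delta q_s+\theta,\qquad\text{where}\quad \theta=M^{-s}\sum_{s'<s}M^{s'}\Delta q_{s'}. \tag{6}$$
Every real coordinate of $\theta$ has absolute value less than $1$.

If $s=12$, go directly to Step 4.

**Step 1: the cells $e$ and $e'$ use the same discs.** By (1) and (6),
$$\partial F_1=\langle\Delta c(p_s),\Delta q_s+\theta\rangle.$$
A pair on which the two centres agree contributes zero. By (2) and Lemma 9(ii), every other pair contributes at least $2$. So (5) forces $\Delta c(p_s)=0$.

**Step 2: the coordinates in $S$ are close modulo $Q$.** Fix a pair of $I$ and its matched coordinate $t\in S$. Write $p,q,v,\alpha,\beta$ for the corresponding complex components of $p_s,q_s,v_s,\alpha_s,\beta_s$. The centre $c=c(p)$ and the number $\gamma=E(u^k_t/Q)$ are the same for $e$ and $e'$.

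By (4), the parameters of the permutation in (2) are $\alpha+O(1/M)$ and $\gamma+O(1/M)$. Both $|p-c|$ and $\lambda$ are $O(M)$. So Lemma 9(i) gives, at each of $e$ and $e'$,
$$q=c+\bar\gamma(p-c)+\lambda\alpha+O(1).$$
Also, (3) gives $\beta=\gamma\alpha+O(M^{-2})$. Taking differences and using (6), we obtain
$$\Delta v=\bar\gamma\Delta p+\lambda\Delta\alpha+O(1),\qquad \Delta\beta=\gamma\Delta\alpha+O(M^{-2}).$$

Since $\langle\Delta\alpha,\bar\gamma\Delta p\rangle=\langle\Delta p,\gamma\Delta\alpha\rangle$, the main terms involving $\Delta p$ cancel:
$$\langle\Delta\alpha,\Delta v\rangle-\langle\Delta p,\Delta\beta\rangle=\lambda|\Delta\alpha|^2+O(1).$$

The functions $\alpha_s$ and $p_s$ are $i$-local. The function $v_s$ is $j$-local, and so is $\beta_s$, because it depends only on $u^j\bmod Q$. We may therefore apply (1) and sum over the at most $N$ pairs:
$$\partial F_2=\lambda\|\Delta\alpha_s\|^2+O(N).$$
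Since $\lambda=N^7$, (5) gives $\|\Delta\alpha_s\|=O(N^{-3})$. Hence, for every $t\in S$, the number $\Delta u^i_t$ is within $O(Q/N^3)$ of a multiple of $Q$.

**Step 3: the coordinates in $S$ are settled.** Apply Observation B with $\Lambda=Q/N^3$, and then Observation A. They show that $u^m|_S$ is $m$-local for each $m$. In particular $\Delta u^k|_S=0$, so (3) gives
$$\|\Delta u^i|_S+\Delta u^j|_S\|\le2M^{12}\sqrt N.$$
By (1) and (5),
$$\langle\Delta u^i|_S,\Delta u^j|_S\rangle=\partial F_3=0.$$
The two vectors are orthogonal, so $\|\Delta u^i|_S\|\le2M^{12}\sqrt N$.

Apply Observation B again, now with $\Lambda=M^{12}\sqrt N$. For $t\in S$, it shows that $u^1_t$ and $u^2_t$ have variation $O(M^{12}\sqrt N)$. By the condition on digit $12$ in (A1), two admissible values with different leading digits differ by more than $NM^{12}$. Thus every $t\in S$ is settled.

**Step 4: the twisted digits agree.** The function $q_s$ is now $i$-local. For $s=12$ this follows from its definition. For $s\le11$ it follows from Step 3, because all four cells use the same permutations for this digit. By (1), (5) and (6),
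$$0=\partial F_4=-M^s\langle\Delta q_s,\Delta q_s+\theta\rangle.$$
If $b$ is a nonzero integer and $|\eta|<1$, then $b(b+\eta)>0$. Hence $\Delta q_s=0$.

This completes the induction. The twelve groups $S_{r,s}$ cover $C_{r+1}$, which proves the lemma. ∎

### Conclusion

By Lemma 10 and induction on $r$, every coordinate is settled. So the four cells use the same permutations everywhere. Together with Observation A, this shows that $\tilde u^m$ is $m$-local for $m=1,2,3$.

Thus $\Delta\tilde u^k=0$, and (3) gives $\Delta\tilde u^j=-\Delta\tilde u^i$. By (1) and (5),
$$0=\partial F_5=-\|\Delta\tilde u^i\|^2.$$
Hence $\Delta\tilde u^1=\Delta\tilde u^2=0$. Inverting the common permutations gives $e=e'$.

The bounds on the number of symbols and on $w$ were proved in Section 5. This proves Theorem 6, and with it Theorems 1 and 2. ∎

## 7. Rainbow four-cycles

For Theorem 4, only squares of type 3 must be excluded. In this case high-dimensional rotations replace the layers, and two tests suffice. The notation in this section is independent of the previous ones.

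*Proof of Theorem 4.* Let $d$ be a large even integer. Put
$$\rho=d^3,\qquad \rho'=\rho+d^2,\qquad Q=d^4,$$
and let $V$ be the volume of a ball of radius $Q$ in $\mathbb R^d$. Define subsets of $\mathbb Z^d$ by
$$X=\{x:Q-\rho\le\|x\|\le Q\},\quad Y=\{y:\|y\|\le Q+2\rho\},\quad B=\{b:\|b\|\le\rho\}.$$
Comparing lattice points with unit cubes gives
$$|X|\sim(1-e^{-1})V,\qquad |Y|\sim e^2V,\qquad |B|\sim d^{-d}V.$$

**Random rotations.** Let $m=\lfloor\varepsilon d^{d-2}\rfloor$, where $\varepsilon>0$ is a small absolute constant. Let $J_1,\dots,J_m$ be independent Haar-random orthogonal conjugates of a fixed skew-symmetric orthogonal matrix. Put
$$A_\ell=d^{-1}\,\mathrm{Id}+\sqrt{1-d^{-2}}\,J_\ell.$$
Each $A_\ell$ is orthogonal and satisfies $\langle p,A_\ell p\rangle=\|p\|^2/d$. By Lemma 7, choose an injection $T_\ell:X\to\mathbb Z^d$, depending only on $A_\ell$, with $\|T_\ell(x)-A_\ell x\|\le\sqrt d$.

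For $(\ell,x,b)\in\{1,\dots,m\}\times X\times B$, put $y=T_\ell(x)+b\in Y$. Call this triple *clean* if $\|y-A_hx\|>\rho'$ for every $h\ne\ell$.

The point $A_hx$ is uniformly distributed on a $(d-2)$-dimensional sphere of radius $r=Q(1-O(1/d))$. A ball of radius $\rho'$ meets this sphere in a cap, possibly empty, of angular radius $\varphi<\pi/2$ with $\sin\varphi\le\rho'/r$. Such a cap has normalized measure at most
$$(\sin\varphi)^{d-2}\le(\rho'/r)^{d-2}=O(d^{2-d}).$$
For small $\varepsilon$, the union bound shows that each triple is clean with probability at least $1/2$. Fix matrices for which at least half the triples are clean.

**The graph.** Each clean triple gives an edge $xy$ between disjoint copies of $X$ and $Y$. Give it the colour $(\ell,b)$, and call $\ell$ its *index*. Since $\|y-A_\ell x\|\le\rho+\sqrt d\le\rho'$, distinct clean triples give distinct edges.

There are $\Omega(V^2/d^2)$ edges and at most $m|B|\le V$ colours. The colouring is proper because each $T_\ell$ is injective.

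Label each edge by the pair of integers
$$\big(\langle x,y\rangle,\ \langle T_\ell(x),y\rangle\big).$$
There are $O(Q^4)$ labels. Keep the edges with the most frequent label. At least $V^2/d^{O(1)}$ edges remain.

**Four-cycles.** Suppose a remaining four-cycle has opposite edges $xy$ and $x'y'$ of the same colour $(\ell,b)$. The first label gives $\langle x-x',y-y'\rangle=0$. The vector $y-y'=T_\ell(x)-T_\ell(x')$ is within $2\sqrt d$ of $A_\ell(x-x')$. Hence
$$\|x-x'\|^2/d\le2\sqrt d\,\|x-x'\|,$$
so $\|x-x'\|\le2d^{3/2}$. It follows that
$$\|y'-A_\ell x\|\le\rho+\sqrt d+2d^{3/2}\le\rho'.$$
The edge $xy'$ comes from a clean triple, so its index must be $\ell$. The same holds for $x'y$. The second label now gives
$$0=\langle T_\ell(x)-T_\ell(x'),y-y'\rangle=\|y-y'\|^2,$$
a contradiction. Thus every four-cycle is rainbow.

Finally, choose the largest even $d$ with $10V\le n$. Increasing $d$ by two multiplies $V$ by $d^{O(1)}$, so $V\ge n/d^{O(1)}$. Also $d\le\log n$ and $|X|+|Y|\le n$. Adding isolated vertices completes the proof. ∎
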